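# Exact isoperimetry in every Cayley graph of $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Cayley graph of $\mathbb Z^d$, and for both the vertex and the edge boundary, we prove an isoperimetric inequality for large sets with no error term. Equality holds for an infinite periodic family of sets, and we characterize the equality cases. We also determine the isoperimetric profile exactly for all large sizes when $d=2$, and up to and including its oscillating term when $d\ge3$. Consequences include the $N^{3/4}$ fluctuation law for all Cayley graphs of $\mathbb Z^2$ and $\mathbb Z^3$, and the optimality and uniqueness of large truncated octahedra in the face-centred cubic lattice.

## 1. Introduction

Let the finite set $B\subset\mathbb Z^d\setminus\{0\}$ generate the group $\mathbb Z^d$. Its Cayley graph has arcs $y\to y+u$ for $u\in B$, and is undirected if $B=-B$. Both the vertex and the edge boundary of a finite set $A$ have the form
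$$E(A)=\sum_{j=1}^m\big(|A+S_j|-|A|\big).$$
In the **vertex problem**, $m=1$ and $S_1=B\cup\{0\}$. In the **edge problem**, the $S_j$ are the pairs $\{0,u\}$ with $u\in B$.

Let $\Phi(n)=\min_{|A|=n}E(A)$, and call $A$ *optimal* if $E(A)=\Phi(|A|)$. Put $S=\sum_j S_j$. The *Wulff shape* is $P=\operatorname{conv}S$, and $v=\operatorname{vol}P$. We write $kS$ for the $k$-fold sumset, and
$$\nabla f(x)=f(x+1)-f(x)\quad\text{(vertex problem)},\qquad \nabla f(x)=f'(x)\quad\text{(edge problem)}.$$

### Previous results

Exact solutions are known for particular graphs. These include the vertex problem in the $\ell_1$ and $\ell_\infty$ grids [WW, VR], and the edge problem in the $\ell_1$ grid [BL] and in some planar lattices [Br, H, SS]. Gupta, Levcovitz, Margolis and Stark [GLMS] classified the vertex-optimal sets of the planar $\ell_1$ grid by comparing each set with a box.

For general $B$, the known results are asymptotic. Ruzsa [R] (vertices) and Barber and Erde [BE] (edges) proved $\Phi(n)\sim dv^{1/d}n^{1-1/d}$. Barber, Erde, Keevash and Roberts [BEKR] proved stability, and recorded the exact problem as open. Mukherjee [Mu] obtained power error terms and quantitative stability for both boundaries. These results place optimal sets within $O(n^{1-1/(4d)})$ points of a Wulff shape.

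Better fluctuation bounds are known for particular lattices [CL]. The sharp order is $n^{3/4}$ for the triangular and cubic lattices [Sch, MPSS], and $n^{(d-1+2^{1-d})/d}$ for the edge problem in the $\ell_1$ grid [MS].

### New results

Let $d\ge2$. The theorems hold for every $B$ and for both problems.

**Theorem 1 (exact inequality).** There are a rational polynomial $p(x)=vx^d+c_2x^{d-2}+\dots+c_d$ and finite sets $T_1,\dots,T_q$, with $q\ge1$, such that for all sufficiently large real $x$,
$$|A|=p(x)\quad\Longrightarrow\quad E(A)\ge\nabla p(x).$$
Equality holds if and only if $A$ is a translate of some $T_i+kS$.

In particular, every Cayley graph of $\mathbb Z^d$ has a finite set all of whose neighbourhoods are exactly vertex-optimal.

To describe $p$ and the $T_i$, let $F$ be a facet of $P$ with primitive outer normal $\ell_F$. An *$F$-half-space* is a nonempty proper subset of $\mathbb Z^d$ that is closed under addition of $S-(S\cap F)$. The sets $\{\ell_F\le h\}$ are examples. A *crystal* is an intersection $Q=\bigcap_FH_F$, with one half-space for each facet. Crystals generalize the boxes of [GLMS].

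For a large crystal close to a dilate of $P$, the size $|Q+kS|$ is a polynomial in $k$. Shift the variable to remove its second coefficient. Then $p$ is the lexicographically largest polynomial obtained, and the $T_i$ represent the crystals attaining it. Only finitely many classes of crystals need be compared.

Define $g$ by $g(p(x))=\nabla p(x)$ for large $x$, and let $D(A)=E(A)-g(|A|)$.

**Theorem 2 (linear stability).** For every sufficiently large set $A$ there is a crystal $Q$ with $|A\triangle Q|\le C|A|^{1/d}D(A)$.

Let $\Lambda_F$ be the group generated by differences of points of $S\cap F$. Let $v_F$ and $\sigma_F$ be the volumes of $F$ relative to the lattices $\Lambda_F$ and $\mathbb Z^d\cap\ker\ell_F$ respectively. Let $\rho>0$ generate $\sum_Fv_F\mathbb Z$, and put $y_0=\frac12\sum_F\sigma_F$. For $d\ge3$ define
$$\psi_F(u)=(d-1)\Big(v_F^{\frac1{d-1}}u^{\frac{d-2}{d-1}}-u\Big),\qquad
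\Psi(y)=\min\{\psi_F(u):F\text{ a facet},\ 0\le u\le v_F,\ u\equiv y\ (\mathrm{mod}\ \rho)\}.$$

**Theorem 3 (the profile).**

(a) Let $d=2$. Write a large integer $b$ as $\nabla(vx^2)+e$, with $2vx\in y_0+\rho\mathbb Z$ and $0\le e<\rho$. Then
$$\Phi(n)\le b\iff n\le vx^2+\gamma(x)+\kappa(e).$$
The $1$-periodic function $\gamma$ and the numbers $\kappa(e)$ are finite maxima defined in §7.

(b) Let $d\ge3$ and $n=vr^d$. Then
$$\Phi(n)=\nabla(vr^d)+r^{d-2}\,\Psi\big(dvr-y_0+O(1/r)\big)+O(r^{d-3}).$$

**Theorem 4 (the $N^{3/4}$ law).** Let $d\in\{2,3\}$. Every optimal set of size $n=vr^d$ differs from a translate of $rP\cap\mathbb Z^d$ in $O(n^{3/4})$ points. If $P$ is not a simplex, this order is attained for infinitely many $n$. For $d\ge4$ the upper bound $O(n^{1-3/(4d)})$ holds.

Strachan [St] determined the leading asymptotics of contact numbers in the face-centred cubic (FCC) lattice. We obtain an exact bound.

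**Corollary 5.** For large real $t$, a set of $n=16t^3+15t^2+6t+1$ points of the FCC lattice has at most $6n-(48t^2+30t+6)$ nearest-neighbour pairs. Equality holds exactly when $t$ is an integer and the set is a regular lattice truncated octahedron of edge length $t$.

Barber and Erde asked whether optimal sets can be chosen nested, at least for large sizes. For $d\ge2$ this fails for edges [SS], and was left open for vertices [BW].

**Corollary 6.** If an undirected Cayley graph of $\mathbb Z^d$ has nested optimal sets of all large sizes, then all the $v_F$ are equal. Hence no such sequence exists for the vertex problem with $S=\{-2,\dots,2\}\times\{-1,0,1\}^{d-1}$, or for the FCC edge problem.

All these results concern large sets. For $d\ge3$ we do not determine $\Phi(n)$ exactly at every size, and for $d\ge4$ we do not claim that the exponent in Theorem 4 is sharp.

Theorem 2 is modelled on a continuum theorem of Figalli and Zhang [FZ], whose proof also distinguishes slices that are more or less than half full. Continuum approximation loses too much to give an exact lattice inequality, so we use an exact induction over the faces of $P$.

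## 2. Preliminaries

The constants $c,C>0$ and those in $O(\cdot)$ depend only on the fixed problem. Statements involving $o(\cdot)$ refer to an arbitrary sequence of instances with $r\to\infty$, and are asserted for all late terms. We use three published results.

**(A)** For $d\ge1$, $\Phi(n)\sim dv^{1/d}n^{1-1/d}$ [R, BE]. For $d=1$ see also [BW].

**(B)** Let $d\ge2$. If $|A|\sim vr^d$ and $E(A)\sim dvr^{d-1}$, then after translation $|A\triangle(rP\cap\mathbb Z^d)|=o(r^d)$ [BEKR].

**(C)** For a convex body $K$, let $\operatorname{Per}_P(K)$ be the integral over $\partial K$ of the support function of $P$ at the unit normal. Let $\alpha$ be the minimum of $\operatorname{vol}(K\triangle P')/\operatorname{vol}K$ over homothets $P'$ of $P$ with the same volume as $K$. Then $\operatorname{Per}_P(K)\ge dv^{1/d}(\operatorname{vol}K)^{1-1/d}(1+c\alpha^2)$ [FMP].

The function $\Phi$ is subadditive, since sets can be placed far apart. It is nondecreasing, since deleting the maximizer of a generic linear functional from $A$ deletes a point from each $A+S_j$.

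For a nonzero linear functional $\ell$, let $X^\ell$ be the set of its maximizers on $X$. Let $\Lambda_\ell$ be the group generated by $S^\ell-S^\ell$, and call its cosets *$\ell$-layers*. The functional
$$E_\ell(A)=\sum_j\big(|A+S_j^\ell|-|A|\big)$$
is additive over layers. On each layer it is a vertex or edge problem of dimension $\dim P^\ell$, whose Wulff shape is a translate of $P^\ell$. (Translating the $S_j$ does not change $E$.) We call it a *face problem*. In dimension zero, $E=0$. For facets we use the subscript $F$, and put $a_F=\max_P\ell_F$.

Fix a large constant $C_0$. An *$\ell$-half-space of height $h$* is a set $H\subset\mathbb Z^d$ with
$$H+S-S^\ell\subset H,\qquad\{\ell\le h-C_0\}\subset H\subset\{\ell\le h\}.$$
It is a union of layers, and $H+S_j=H+s$ for each $s\in S_j^\ell$.

For facets this agrees with §1, with $h=\max_H\ell_F$, because the monoid $\mathcal M_F$ generated by $S-S^F$ contains $\{\ell_F\le-C_0\}$. To see this, take $u\in\mathcal M_F$ with $\ell_F(u)<0$. The monoid contains $\Lambda_F$. Its image in the finite group $\mathbb Z^d/(\Lambda_F+\mathbb Zu)$ is a generating submonoid, hence the whole group. Now add multiples of $u$ to a set of representatives.

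The sets $(A\cap H)+S_j$ and $(A\setminus H)+S_j^\ell$ lie respectively inside and outside $H+S_j$. This gives the *slicing inequality*
$$E(A)\ge E(A\cap H)+E_\ell(A\setminus H).\tag{1}$$

## 3. Blocks and their polynomials

We need a class of sets that is preserved on passing to layers. Fix a finite list of nonzero functionals $\ell_i$ that includes an outer normal of every facet, and put $a_i=\max_P\ell_i$. An *$(r,\delta)$-block* is a set $Q=\bigcap_iH_i$, where $H_i$ is an $\ell_i$-half-space of height $h_i$, and
$$|h_i-ra_i|\le\delta,\qquad1\le\delta\le\varepsilon_0r.$$
Here $\varepsilon_0$ is a small constant. Only finitely many lists will occur: the facet normals of $P$ and their restrictions to faces.

For $k\in\mathbb Z^m$, let $Q[k]=\bigcap_i(H_i+\sum_jk_js_{ij})$, where $s_{ij}\in S_j^{\ell_i}$. For $t\in\mathbb Z$, write $Q[t]=Q[(t,\dots,t)]$. This has heights $h_i+ta_i$.

**Lemma 7.** Fix $R$, and let $\varepsilon_0$ be small enough. For every $y\in\mathbb Z^d$ there is a vertex $w=\sum_jw_j$ of $P$, with $w_j\in S_j$, such that $Q[k]$ and $Q+\sum_jk_jw_j$ agree within distance $R$ of $y$ whenever $\|k\|_\infty\le R$. If $y\in Q$ and $\ell_i(y)=ra_i-o(r)$, then $w\in P^{\ell_i}$.

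*Proof.* A vertex of the smallest face containing a point $z\in P$ maximizes every $\ell_i$ that $z$ maximizes. By compactness there is $\eta>0$ with the following property: each $z$ within $\eta$ of $P$ has a vertex $w$ such that, for every $i$, either $\ell_i(w)=a_i$ or $\ell_i(z)\le a_i-\eta$.

Apply this to $z=y/r$. In the first case we may take $s_{ij}=w_j$. In the second, the $i$th constraint is inactive near $y$. If $y/r$ is farther than $\eta$ from $P$, both sets are empty near $y$. ∎

The next lemma is a uniform version, for blocks, of Khovanskii's theorem on polynomial growth of sumsets [K].

**Lemma 8.** Let $Q$ be an $(r,\delta)$-block, with $d\ge1$. There are a *radius* $x=x(Q)=r+O(\delta)$ and a rational polynomial
$$p_Q(X)=vX^d+\sum_{i=2}^dc_i(Q)X^{d-i},\qquad c_i(Q)=O(\delta^i),$$
such that $Q+tS=Q[t]$ and $|Q[t]|=p_Q(x+t)$ for all integers $t\ge0$. Moreover $E(Q)=\nabla p_Q(x)$.

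*Proof.* Let $e_j$ be the $j$th unit vector. The inclusion $Q+S_j\subset Q[e_j]$ is immediate, and Lemma 7 gives the reverse inclusion. Hence $Q+tS=Q[t]$.

Let $f(t,y)=1_{Q[t]}(y)$. For each vertex $w$, consider the operator taking $f$ to $f(t+1,y)-f(t,y-w)$. These operators commute. By Lemma 7, near each point one of them annihilates $f$, so their product annihilates $f$. Summing over $y$ shows that a fixed iterated difference of $|Q[t]|$ vanishes. Thus $|Q[t]|$ is a polynomial in the range $r+t\ge\delta/\varepsilon_0$.

In this range it equals $v(r+t)^d+O(\delta(r+t)^{d-1})$. Interpolation on $\delta/\varepsilon_0\le r+t\le2\delta/\varepsilon_0$ shows that the coefficient of $(r+t)^{d-i}$ is $O(\delta^i)$. A shift by $O(\delta)$ removes the second coefficient and gives $p_Q$.

The formula for $E(Q)$ is now clear in the vertex problem. In the edge problem, $w_j$ takes only two values. The same operator argument then shows that $N(k)=|Q[k]|$ is affine in each variable on $\{0,\dots,m\}^m$. The diagonal of this multi-affine polynomial agrees with $p_Q(x+t)$ at $m+1$ points, hence identically, as $m\ge d$. Therefore $p_Q'(x)=\sum_j(N(e_j)-N(0))=E(Q)$. ∎

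Let $d\ge2$, and define $g_0$ by $g_0(vr^d)=\nabla(vr^d)$. Then
$$g_0'(vr^d)=\frac{d-1}r+O(r^{-2}).\tag{2}$$
Lemma 8 gives $E(Q)=\nabla(vx^d)+(d-2)c_2(Q)x^{d-3}+O(\delta^3x^{d-4})$. Expanding $g_0(|Q|)$ by (2), we obtain
$$E(Q)-g_0(|Q|)=-c_2(Q)x^{d-3}+O(\delta^3x^{d-4}).\tag{3}$$

## 4. Peeling a block

Let $d\ge1$ and let $Q$ be an $(r,\delta)$-block with $\delta=o(r)$. Let $X\subset Q$ and $W=Q\setminus X$, with $|W|=o(r^d)$. Put
$$Q_0=Q,\qquad Q_t=\{y\in\mathbb Z^d:\ell_i(y)\le h_i-bt\text{ for all }i\}\quad(t\ge1).$$
The constant $b\ge C_0$ is chosen so that $Q_{t+1}+S-S\subset Q_t$. Define
$$\Delta(Q_t)=E(Q_t)-E(X\cap Q_t),\qquad M_t=|W\cap Q_t|,\qquad m_t=M_t-M_{t+1}.$$
Let $\tau$ be the first $t$ with $\Delta(Q_t)\le0$.

For $t<\tau$, pass from $Q_t$ to $Q_{t+1}$ by lowering the half-spaces one at a time. Split the set removed by the $i$th lowering into its nonempty intersections with $\ell_i$-layers. These are the *pieces of stage $t$*. For such a piece $K$, put $t_K=t$ and $\Delta(K)=E_{\ell_i}(K)-E_{\ell_i}(X\cap K)$.

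Call the nonzero elements of $\bigcup_j(S_j-S_j)$ *directions*, and let $\beta(Y)$ be the maximum of $|Y\setminus(Y+u)|$ over directions $u$. For each direction $u$, the set $Y$ meets at most $\beta(Y)$ of the lines $y+\mathbb Zu$.

**Lemma 9.**

(a) For $t<\tau$ we have $\beta(W\cap Q_{t+1})<Cm_t$. Also $\tau\le C|W|^{1/d}=o(r)$.

(b) Each piece of stage $t$ is a translate of an $(r,O(\delta+t))$-block for its face problem.

(c) For $t<\tau$ we have $\Delta(Q_t)\le\Delta(Q_{t+1})+\sum_{t_K=t}\Delta(K)$. Hence $E(Q)-E(X)\le\sum_K\Delta(K)$.

*Proof.* (a) Let $W'=W\cap Q_{t+1}$. Since $W'+S-S\subset Q_t$,
$$E(Q_t\setminus W')-E(Q_t)=\sum_j\big(|W'|-|\{y:y-S_j\subset W'\}|\big)\ge\beta(W').$$
Deleting a point changes $E$ by $O(1)$, so $0>-\Delta(Q_t)\ge\beta(W')-Cm_t$. In particular $m_t\ge1$.

The Loomis–Whitney inequality gives $\beta(W')\ge c|W'|^{1-1/d}$ when $W'\ne\emptyset$. It follows that $m_t\ge cM_t^{1-1/d}$. Thus $M_t^{1/d}-M_{t+1}^{1/d}\ge c$ for $t<\tau$, which bounds $\tau$.

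(b) Put $\delta'=\delta+t$ and $G=P^{\ell_i}$. The piece is $Q'\cap L$, where $L$ is an $\ell_i$-layer and $Q'$ is the current $(r,O(\delta'))$-block. Its points satisfy the linear inequalities defining $rG$ up to $O(\delta')$, so they lie within $O(\delta')$ of $rG$. Translate by a point of $L$ within $O(\delta')$ of a vertex of $rG$. The constraints $\ell_k$ of $Q'$ are of three kinds.

- If $\ell_k=a_k$ throughout $G$, the half-space is $\Lambda_{\ell_i}$-invariant. It meets $L$, so it contains $L$.
- If $\ell_k=a_k$ on a nonempty proper face of $G$, then $(S^{\ell_i})^{\ell_k}\subset S^{\ell_k}$. The half-space therefore restricts to a half-space of the face problem, of the required height. Every facet normal of $G$ arises in this way.
- If $\ell_k<a_k$ on $G$, the constraint holds everywhere within $O(\delta')$ of $rG$. On $L$ it therefore follows from those of the second kind.

(c) Consider one lowering, from $Q'$ to $Q''$. We claim that (1) is an equality for $Q'$. Let $y\in Q'\setminus Q''$ and $s\in S_j$. Lemma 7 gives $y+s\in Q'+w_j$ with $w_j\in S_j^{\ell_i}$. Hence
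$$Q'+S_j=(Q''+S_j)\cup\big((Q'\setminus Q'')+S_j^{\ell_i}\big),$$
which proves the claim. Now subtract (1) for $X\cap Q'$, and sum over the lowerings. ∎

**Lemma 10.** Let $d\ge1$ and let $Q$ be an $(r,\delta)$-block with $\delta=o(r)$.

(a) Every set $X$ with $|X|\le vr^d/2$ satisfies $E(X)\ge(d+\frac12)|X|/r$.

(b) If $X\subset Q$ and $|X|\ge|Q|/3$, then $E(Q)-E(X)\le(d-\frac12)|Q\setminus X|/r$.

(c) Every $X\subset Q$ satisfies $E(Q)-E(X)\le(d+C\delta/r)|Q\setminus X|/r$.

*Proof.* For large $|X|$, part (a) follows from (A) and $d2^{1/d}\ge d+\log2$. For nonempty $X$ of bounded size, use $E(X)\ge1$.

We prove (b) and (c) by induction on $d$. Part (c) is trivial in dimension zero. For (b), pass to a subsequence on which $|X|/|Q|\to\theta\in[\frac13,1]$. If $\theta<1$, then (A) and Lemma 8 bound the upper limit of $r(E(Q)-E(X))/|Q\setminus X|$ by
$$d\,\frac{1-\theta^{1-1/d}}{1-\theta}\le d-\frac{\theta\log(1/\theta)}{1-\theta}\le d-\frac{\log3}2<d-\frac12.$$
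If $\theta=1$, peel $Q$ and apply (c) to the pieces, which are disjoint and have smaller dimension. This gives the bound $(d-1+o(1))|Q\setminus X|/r$.

For (c), we may now assume $|X|<|Q|/3$. Combine (a) with $E(Q)\le d|Q|/r+C\delta r^{d-2}$, which follows from Lemma 8. ∎

## 5. Comparison with a crystal

From now on $d\ge2$. Call $A$ *near-optimal* if $|A|\sim vr^d$ and $E(A)\sim dvr^{d-1}$. In this section $A$ is near-optimal and translated as in (B).

If $H$ is an $F$-half-space of height at least $ra_F-o(r)$, then $|A\cap H|\sim vr^d$. So (A) gives
$$E(A)-E(A\cap H)\le o(r^{d-1}).\tag{4}$$

**Lemma 11.** Let $L,L'$ be $F$-layers with $L'\subset L+\mathcal M_F$ and $\ell_F(L')\ge ra_F-o(r)$. Then $|A\cap L'|\ge|A\cap L|-o(r^{d-1})$.

*Proof.* Let $H=\{\ell_F<\ell_F(L')\}$, and fix $s_j\in S_j^F$. Since $(A\cap H)+S_j-s_j\subset H$,
$$E(A)-E(A\cap H)\ge\sum_j\sum_{N}\big(|(A+S_j-s_j)\cap N|-|A\cap N|\big),$$
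where $N$ ranges over the layers outside $H$. Every term is nonnegative.

There is a chain of layers $L=L_0,\dots,L_k=L'$ of strictly decreasing height, in which each step adds some $s-s_j$ with $s\in S_j$. The corresponding term, with $N=L_i$, is at least $|A\cap L_{i-1}|-|A\cap L_i|$. Sum along the chain and use (4). ∎

**Proposition 12.** There is a crystal $Q$ with heights $ra_F+o(r)$ that has the following properties.

(a) The set $A\setminus Q$ is partitioned into *islands* $U$. Each lies in an $F$-layer for some facet $F=F(U)$ and has $|U|\le v_Fr^{d-1}/2$. Moreover $E(A)\ge E(A\cap Q)+\sum_UE_F(U)$.

(b) When $Q$ is peeled with $X=A\cap Q$, every piece $K$ has $|A\cap K|\ge|K|/3$.

(c) $\displaystyle E(A)-E(Q)\ge\frac{d-1}r(|A|-|Q|)+\frac{|A\triangle Q|}{2r}$.

*Proof.* Call an $F$-layer $L$ *heavy* if $|A\cap L|\ge v_Fr^{d-1}/2$. Let $H_F$ be the union of $L+\mathcal M_F$ over the heavy layers, and let $h_F$ be its height.

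Fix a small $\varepsilon>0$. By (B), some heavy layer has height at least $ra_F-\varepsilon r$. Suppose that a heavy layer had height at least $ra_F+\varepsilon r$. By Lemma 11, every layer with height in $(ra_F,\,ra_F+\varepsilon r-C_0]$ would contain at least $cr^{d-1}$ points of $A$, contradicting (B). Hence $h_F=ra_F+o(r)$. Put $Q=\bigcap_FH_F$.

Applying (1) to the $H_F$ in turn gives (a), since layers outside $H_F$ are not heavy.

For (b), write a piece as $K=L\cap\bigcap_{F'}H'_{F'}$. Here $L\subset H_F$ is an $F$-layer of height $ra_F-o(r)$, and the $H'_{F'}$ are the current half-spaces. Lemma 11 gives $|A\cap L|\ge(\frac12-o(1))v_Fr^{d-1}$.

If $F'$ is equal or parallel to $F$, then $L\subset H'_{F'}$. Otherwise some $u\in S_j^{F'}-S_j^{F'}$ has $\ell_F(u)\ne0$. Each line $y+\mathbb Zu$ meets $L$ at most once, so (1) and (4) give
$$|(A\cap L)\setminus H'_{F'}|\le E_{F'}(A\setminus H'_{F'})=o(r^{d-1}).$$
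Since $|K|\sim v_Fr^{d-1}$, part (b) follows.

Finally, apply Lemma 10 in dimension $d-1$ to the islands and the pieces. With Lemma 9(c), this gives
$$E(A)-E(A\cap Q)\ge\frac{d-\frac12}r|A\setminus Q|,\qquad E(Q)-E(A\cap Q)\le\frac{d-\frac32}r|Q\setminus A|.$$
Together these prove (c). ∎

## 6. Proofs of Theorems 1 and 2

All crystals below are translates of blocks, and come with their half-spaces. Two crystals are in the same *class* if they differ by a translation and a shift $Q\mapsto Q[t]$. Define the *skew*
$$\delta(Q)=1+\min_{\lambda\in\mathbb R,\ z\in\mathbb R^d}\ \max_F|h_F-\lambda a_F-\ell_F(z)|.$$
Both $p_Q$ and $\delta(Q)$ depend only on the class. A crystal with heights $ra_F+o(r)$ is a translate of an $(x(Q),O(\delta(Q)))$-block.

There are finitely many $F$-half-spaces of a given height, because a slab contains finitely many layers. Hence only finitely many classes have skew below a given bound.

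**Lemma 13.**

(a) $c_2(Q)\le C-c\,\delta(Q)^2$.

(b) $dv\,x(Q)\in y_0+\rho\mathbb Z$, and adding one layer to $H_F$ increases $dv\,x(Q)$ by $v_F$. Every large $x$ with $dvx\in y_0+\rho\mathbb Z$ is the radius of a crystal of skew $O(1)$.

*Proof.* Suppose that $H_F$ consists of $\{\ell_F\le h'\}$, with $h'\in\mathbb Z$, and $N$ further layers. There are $\sigma_F/v_F$ layers at each height. Define the effective height
$$\tilde h_F=h'+\tfrac12+Nv_F/\sigma_F.$$
Write $\bar Y=Y+[-\frac12,\frac12)^d$. The function $1_{\bar H_F}-1_{\{\ell_F\le\tilde h_F\}}$ on $\mathbb R^d$ is $\Lambda_F$-periodic and supported in a slab of bounded width. Its integral over a period cell is zero. For $N=0$ this follows from central symmetry, and each further layer adds $1$ to both terms.

Let $K_t=\{z\in\mathbb R^d:\ell_F(z)\le\tilde h_F+ta_F\text{ for all }F\}$. Outside a bounded neighbourhood of the pairwise intersections of its bounding hyperplanes, $1_{\overline{Q[t]}}-1_{K_t}$ is locally zero or a translate of one of these periodic functions. Cancelling whole cells gives
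$$|Q[t]|=\operatorname{vol}K_t+O(t^{d-2}).\tag{5}$$
Here $t$ is large in terms of $Q$, but the implied constant is independent of $Q$.

Comparing coefficients of $t^{d-1}$ gives $dv\,x(Q)=\sum_F\sigma_F\tilde h_F$. This proves the first sentence of (b). We can always add a lowest missing layer to $H_F$, or remove a highest layer. So each of the finitely many admissible residues of $x$ modulo $1$ occurs, and shifting proves the rest of (b).

For (a), we may assume that $\delta=\delta(Q)$ is large. Each homothet of $P$ differs from $K_t$ by at least $c\delta$ in some facet height. For large $t$, the quantity $\alpha$ in (C) is therefore at least $c\delta/t$.

Put $R(t)=(\operatorname{vol}K_t/v)^{1/d}$. Since $\frac d{dt}\operatorname{vol}K_t=\operatorname{Per}_P(K_t)$, (C) gives $R'(t)\ge1+c\delta^2/t^2$. By (5), $R(t)-t\to x(Q)$. Integrating from $t$ to $\infty$ yields $R(t)\le t+x(Q)-c\delta^2/t$. Substituting this in (5) proves (a). ∎

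By Lemma 13(a), some crystal lexicographically maximizes $(c_2(Q),\dots,c_d(Q))$, and only finitely many classes do so. Let $p$ be their common polynomial, and let $T_1,\dots,T_q$ represent these classes. The resulting function $g$ also satisfies (2), and $g-g_0=O(r^{d-3})$ at $vr^d$. By (3) and Lemma 13(a), a crystal with large radius $x$ and skew $\delta=o(x)$ satisfies
$$(c\delta^2-C)x^{d-3}\le D(Q)\le C\delta^2x^{d-3}.\tag{6}$$

We claim that $D(Q)\ge0$, with equality exactly when $p_Q=p$. If $p_Q=p$, then $D(Q)=0$ by Lemma 8. If $\delta$ is large, then $D(Q)>0$ by (6).

Finitely many polynomials remain. For each, $p-p_Q$ has leading term $\mu X^{d-i}$ with $\mu>0$ and $i\ge2$. If $p_Q(x)=p(x')$, then $x-x'\sim\mu x^{1-i}/(dv)$. Therefore
$$D(Q)=\nabla p_Q(x)-\nabla p(x')=\big((d-1)-(d-i)+o(1)\big)\mu x^{d-1-i}>0,$$
which proves the claim.

For near-optimal $A$, Proposition 12(c) and (2) now give
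$$D(A)\ge D(Q)+\frac{|A\triangle Q|}{3r},\qquad D(Q)\ge0.\tag{7}$$

Any sequence with $|A|\to\infty$ and $D(A)\le0$ is near-optimal. By (7), its late terms are crystals with polynomial $p$. They therefore have $D(A)=0$ and are translates of some $T_i[k]=T_i+kS$. Conversely, these sets give equality by Lemma 8. This proves Theorem 1.

Theorem 2 follows from (7) for near-optimal sets. It is trivial for sets with $D(A)\ge cr^{d-1}$, where $|A|=vr^d$. ∎

## 7. The profile and the fluctuations

Let $A$ be optimal of size $n=vr^d$. Lemma 13(b) and the monotonicity of $\Phi$ give $D(A)=O(r^{d-2})$. By (6) and (7), its crystal $Q$, of skew $\delta$, satisfies
$$\delta^2=O(r),\qquad|A\triangle Q|=O(r^{d-1}),\qquad x(Q)=r+O(1).\tag{8}$$
Thus $A$ differs from a translate of $rP\cap\mathbb Z^d$ in $O(\delta r^{d-1})$ points. This proves the upper bound of Theorem 4 for $d=2$. For $d\ge3$ we must show that $\delta^4=O(r)$.

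We will use one construction. Let $Q$ be any crystal and $L$ a lowest $F$-layer outside $H_F$. Suppose that $U\subset L$ lies at depth at least a large constant in all the other half-spaces. If $s\in S_j\setminus S_j^F$ and $s_j\in S_j^F$, then $U+s-s_j\subset Q$. Hence, for disjoint sets $U$ of this kind,
$$E\Big(Q\cup\bigcup U\Big)\le E(Q)+\sum_UE_F(U).\tag{9}$$

### 7.1. Proof of Theorem 3(a)

Let $d=2$. A crystal of radius $x$ has size $vx^2+c_2(Q)$ and boundary $\nabla(vx^2)$. Let $\gamma(x)$ be the largest $c_2(Q)$ among crystals with radius congruent to $x$ modulo $1$. It exists by Lemma 13.

Let $\kappa(e)$ be the largest value of $\sum|U_i|$ over finite families of finite sets $U_i\subset\Lambda_{F_i}$ with $\sum E_{F_i}(U_i)\le e$. This is finite for $e<\rho$. Indeed, $E_F(U)\ge1$ for nonempty $U$, and $E_F(U)\ge v_F\ge\rho$ for large $U$, by (A) and integrality.

Place translates of an optimal family near the middles of the sides of a crystal attaining $\gamma(x)$. By (9), we obtain a set of size $vx^2+\gamma(x)+\kappa(e)$ with boundary at most $b$.

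Conversely, let $A$ be a largest set with $E(A)\le b$, and let $|A|=vr^2$. Then $D(A)=O(1)$, so (8) holds, and $r=x+O(1)$. Each piece has $E_F(K)=v_F\le E_F(A\cap K)$, by Lemma 8 and Proposition 12(b). Thus
$$b\ge E(A)\ge E(Q)+\sum_UE_F(U),$$
and there are $O(1)$ islands.

Let $\nu$ be the sum of $v_F$ over the islands with $E_F(U)\ge v_F$. The other islands have bounded size. The number $\nu'=2v(x-x(Q))$ satisfies $\nu'+e\ge\nu$. Both $\nu$ and $\nu'$ lie in $\rho\mathbb Z$, so $\nu'\ge\nu\ge0$. Now
$$vx^2-O(1)\le|A|\le vx^2-\nu'x+\nu r/2+O(1),$$
which forces $\nu'=0$. So $Q$ has radius $x$ and the islands have total cost at most $e$. Therefore $|A|\le vx^2+\gamma(x)+\kappa(e)$. Monotonicity of $\Phi$ completes the proof. ∎

### 7.2. Two finer estimates

**Lemma 14.** Let $d\ge2$, let $Q$ be an $(r,\delta)$-block with $\delta=o(r)$, and let $X\subset Q$ have $|X|\ge|Q|/3$. With $w=|Q\setminus X|$,
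$$E(Q)-E(X)\le dv^{1/d}\big[(vr^d)^{1-1/d}-(vr^d-w)^{1-1/d}\big]+C\delta w/r^2.$$

*Proof.* Suppose first that $w\ge\delta r^{d-1}$. By Theorem 1 and (3), the left side is at most $g(|Q|)-g(|X|)+C\delta^2r^{d-3}$. The claim follows from (2) and $|Q|=vr^d+O(\delta r^{d-1})$.

Now let $w<\delta r^{d-1}$. We may assume $E(X)\le E(Q)$, so $X$ is near-optimal. By concavity, the first term on the right is at least $(d-1)w/r$. Peel $Q$. It suffices to show that every piece satisfies
$$\Delta(K)\le(d-1+C\delta/r)|K\setminus X|/r.$$
Lemma 10 gives this unless $K$ lies in an $F$-layer $L'$ for a facet $F$, has dimension $d-1$, and satisfies $|X\cap K|<|K|/3$.

In that case $|X\cap L'|\le(\frac13+o(1))v_Fr^{d-1}$. By Lemma 11, the same bound holds for every layer with height between $\ell_F(L')+C_0$ and $ra_F-C\delta$. Each such layer contains $(1+o(1))v_Fr^{d-1}$ points of $Q$. Since $w<\delta r^{d-1}$, there are $O(\delta)$ of them, so $t_K=O(\delta)$. Lemmas 9(b) and 10(c) give the required bound. ∎

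**Lemma 15.** Let $d\ge3$. The function $\Psi$ is continuous, and $\Psi(-s)\le s$ for $s\ge0$. If $\lambda_i\ge\Psi(\xi_i)$ and $\sum\lambda_i\le C$, then for some $c>0$ depending on $C$,
$$\Psi\Big(\sum\xi_i\Big)\le\sum\lambda_i-c\sum_{i<j}\lambda_i\lambda_j.$$

*Proof.* On $[0,\rho]$, the periodic function $\Psi$ is the minimum of finitely many translates of the concave functions $\psi_F$. It vanishes at both endpoints. Since $\psi_F(v_F)=0$ and $\psi_F'(v_F)=-1$, the first assertions follow.

On $(0,v_F]$ we have $(\psi_F')^2\le-C\psi_F''$. Hence $-\log(1-\eta\psi_F)$ is concave for small $\eta>0$. The periodic function $-\log(1-\eta\Psi)$ is then concave on $[0,\rho]$ and zero at the endpoints. Such a function is subadditive: for two arguments in $[0,\rho]$, use concavity if their sum is at most $\rho$, and reflect otherwise. Taking $\eta\sum\lambda_i\le1$, we obtain
$$1-\eta\Psi\Big(\sum\xi_i\Big)\ge\prod_i(1-\eta\lambda_i)\ge1-\eta\sum\lambda_i+\tfrac12\eta^2\sum_{i<j}\lambda_i\lambda_j.\qquad∎$$

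### 7.3. Proof of Theorem 3(b) and of $\delta^4=O(r)$

Let $d\ge3$. Put $y=dvr-y_0$ and $Z=(\Phi(n)-g_0(n))/r^{d-2}$.

**Upper bound.** Let $C_1$ be a large constant, and choose $F,u$ attaining $\Psi(y+C_1/r)$. By Lemma 13(b), there is a crystal of bounded skew and radius $r-(u-C_1/r)/(dv)$. Its size is $n-ur^{d-1}+(C_1+O(1))r^{d-2}$, where the $O(1)$ is independent of $C_1$. Its boundary is $g_0(n)-(d-1)ur^{d-2}+O(r^{d-3})$.

In a lowest missing $F$-layer, add the points of a centrally placed homothet of $F$ with ratio $(u/v_F)^{1/(d-1)}r-C$. Add nothing if this ratio is negative. For large $C_1$, the resulting set has at least $n$ points. By (9), Lemma 8 and monotonicity,
$$Z\le\Psi(y+C_1/r)+O(1/r).\tag{10}$$

**Lower bound.** Take $A,Q,\delta$ as in (8), and peel $Q$ with $W=Q\setminus A$. Let $C_2$ be another large constant. Let $t^*$ be the first $t$ such that $t=\tau$ or $m_t\le C_2r^{d-2}$. By (2), (8), Proposition 12(a) and Lemma 9(c),
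$$\begin{aligned}r^{d-2}Z\ge{}&\big[E(Q)-g_0(|Q|)\big]+\sum_U\Big[E_F(U)-\tfrac{d-1}r|U|\Big]\\&+\sum_{t_K<t^*}\Big[\tfrac{d-1}r|W\cap K|-\Delta(K)\Big]+\Big[\tfrac{d-1}rM_{t^*}-\Delta(Q_{t^*})\Big]-O(r^{d-3}).\end{aligned}$$
We estimate the four terms, each divided by $r^{d-2}$.

*The crystal.* Put $s_0=(v\,x(Q)^d-|Q|)/r^{d-1}$, so that $s_0=-c_2(Q)/r+O(\delta^3/r^2)$. By (3), the first term is $s_0+O(\delta^3/r^2)$.

*The islands.* For each $F$, merge groups of islands as long as their combined size is at most $v_Fr^{d-1}/2$. By (8), only $O(1)$ groups remain. Use subadditivity and Theorem 1 for the face problem. A group of size $ur^{d-1}$ then contributes at least $\psi_F(u)-O(1/r)$. Record the pair $(\xi,\lambda)=(u,\psi_F(u))$.

*The early pieces.* Put $s_K=|W\cap K|/r^{d-1}$. By Lemma 14 in dimension $d-1$, the piece $K$ contributes at least $\psi_F(v_F-s_K)-C(\delta+t_K)s_K/r$. Record the pair $(-s_K,\psi_F(v_F-s_K))$. Proposition 12(b) and concavity give $cs_K\le\psi_F(v_F-s_K)\le s_K$.

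*The core.* We claim that
$$\Delta(Q_{t^*})\le(d-2)M_{t^*}/r+O(r^{d-3}).\tag{11}$$
This is clear if $t^*=\tau$. Otherwise Lemma 9(a) gives $\beta(W\cap Q_{t^*})=O(r^{d-2})$. Each remaining piece $K$ then has $|W\cap K|=O(r^{d-2})$, so it can itself be peeled.

By Lemma 10, each resulting piece $K'$ has $\Delta(K')\le(d-2)|W\cap K'|/r$, unless it has dimension $d-2$ and $|W\cap K'|>\frac23|K'|$. An exceptional piece has $\Delta(K')=O(r^{d-3})$. It remains to show that there are $O(1)$ exceptional pieces.

Fix a $(d-2)$-face with layer group $\Lambda$, and two directions $u,u'$ that are linearly independent modulo the span of $\Lambda$. A coset of $\Lambda+\mathbb Zu$ containing an exceptional piece for this face contains at least $cr^{d-2}$ lines in direction $u$ that meet $W\cap Q_{t^*}$. So there are $O(1)$ such cosets, and likewise for $u'$. The exceptional pieces therefore lie in $O(1)$ cosets of $\Lambda$. Each coset contains $O(r^{d-2})$ points of $Q$, and hence $O(1)$ exceptional pieces. This proves (11).

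With $s^*=M_{t^*}/r^{d-1}$, the core contributes at least $s^*-O(1/r)$. Record the pair $(-s^*,s^*)$.

*Combining the terms.* The recorded pairs satisfy $\lambda_i\ge\Psi(\xi_i)$ and $\sum\lambda_i\le C$. Counting the points of $A$ and using Lemma 13(b) gives
$$y+O(1/r)\equiv-s_0+\sum\xi_i\pmod\rho.$$
The four estimates give
$$Z\ge s_0+\sum\lambda_i-\frac{C\delta^3}{r^2}-\frac Cr\sum_{t_K<t^*}(\delta+t_K)s_K-O(1/r).\tag{12}$$
Only the last error term depends on $C_2$.

Every stage before $t^*$ has $m_t>C_2r^{d-2}$. Pairing each piece with the pieces of earlier stages gives
$$\sum_{i<j}\lambda_i\lambda_j\ge\frac{cC_2}r\sum_{t_K<t^*}t_Ks_K.$$
Fix $C_2$ so large that the quadratic gain in Lemma 15 absorbs the terms $t_Ks_K$ in (12).

Suppose that $\delta$ exceeds a large constant. Change $s_0$ by $O(1/r)$ so that $-s_0+\sum\xi_i\equiv y+C_1/r$. Lemma 13(a) and (8) give $c\delta^2/r\le s_0\le C$. Apply Lemma 15 to the recorded pairs together with two copies of $(-s_0/2,s_0/2)$. The additional gain is at least $c(s_0^2+s_0\sum s_K)$, which dominates the errors involving $\delta$ in (12). Hence
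$$Z\ge\Psi(y+C_1/r)+c\delta^4/r^2-O(1/r).$$
Comparison with (10) gives $\delta^4=O(r)$. This completes the upper bounds in Theorem 4.

If instead $\delta$ is bounded, then $s_0=O(1/r)$, and Lemma 15 gives $Z\ge\Psi(y+O(1/r))-O(1/r)$. In both cases, (10) and the intermediate value theorem give Theorem 3(b). ∎

### 7.4. Sharpness in Theorem 4

Suppose that $P$ is not a simplex, so it has at least $d+2$ facets. There is then an integer vector $(\eta_F)$ with $\sum\sigma_F\eta_F=0$ that is not of the form $(\ell_F(z))$. It is not of the form $(\lambda a_F+\ell_F(z))$ either, since $\sum\sigma_Fa_F=dv$ and $\sum\sigma_F\ell_F=0$.

Take a crystal of bounded skew and large radius $x$. Translate each $H_F$ so as to raise its height by $j\eta_F$. The new crystal $Q'$ has radius $x$ and skew of order $j$. For large $j=o(x)$, it differs from every homothet of $P$ in at least $cjx^{d-1}$ lattice points. It suffices to show that $Q'$ is optimal for the following values of $j$, with $\varepsilon>0$ small and fixed.

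For $d=2$, take $j=\lfloor\varepsilon x^{1/2}\rfloor$. By (6), $D(Q')<1$. Theorem 1 and integrality show that $Q'$ is optimal.

For $d=3$, take $j=\lfloor\varepsilon x^{1/4}\rfloor$. Let $A$ be optimal with $|A|=|Q'|$, and let $Q$ be its crystal, constructed with $r=x$. By (6) and (7), $\delta(Q)=O(j)$ and $|A\triangle Q|\le Cj^2x$. Since radii are discrete, $x(Q)=x$.

A crystal of radius $x$ satisfies
$$E(Q)-|Q|/x=\nabla(vx^3)-vx^2-c_3(Q)/x.$$
For both $Q$ and $Q'$, the last term is $O(j^3/x)=o(1)$.

Put $w=|Q\setminus A|\le C\varepsilon^2x^{3/2}$. Apply Lemma 10(a) to the islands and Lemma 14 to the pieces, recalling that $\tau\le Cw^{1/3}$. This gives
$$E(A)-\frac{|A|}x\ge E(Q)-\frac{|Q|}x-\frac{Cw^2}{x^3}-\frac{C(j+w^{1/3})w}{x^2}.$$
The errors total $O(\varepsilon^{8/3})+o(1)$. So $E(A)>E(Q')-1$, and $Q'$ is optimal. ∎

## 8. The corollaries

**Proof of Corollary 5.** Identify the FCC lattice with the root lattice $A_3$, and let $B$ consist of its six positive roots. The number of nearest-neighbour pairs in $A$ is $6|A|-E(A)$.

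The Wulff shape $P$ is the permutohedron, a regular truncated octahedron. Its edges are primitive and form a lattice basis at each vertex. Its Ehrhart polynomial is $16t^3+15t^2+6t+1$. It has eight hexagons with $v_F=\sigma_F=3$, and six squares with $v_F=\sigma_F=1$. The roots in $\ker\ell_F$ generate that sublattice, and the other roots have $\ell_F=\pm1$. So the $F$-half-spaces are just the sets $\{\ell_F\le h_F\}$.

Let $V(h)$ be the volume polynomial in the facet heights, and put $\tilde h_F=h_F+\frac12$. The Khovanskii–Pukhlikov formula for unimodular polytopes [KP] reads
$$|Q|=\prod_F\frac{\partial_F}{1-e^{-\partial_F}}\,V(h)=\Big(1-\tfrac1{24}\sum_F\partial_F^2\Big)V(\tilde h).$$

The Hessian of $V$ at $(a_F)$ has entry $1$ for adjacent facets and $0$ for other distinct facets. Centre $P$ at the origin, so that its heights are $\frac32$ on hexagons and $2$ on squares. Euler's identity then gives diagonal entries $-3$ for hexagons and $-2$ for squares.

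Let $J$ be the quadratic form of this Hessian. Let $\Sigma_6$ and $\Sigma_4$ be the sums of $\tilde h_F$ over hexagons and over squares, and put $Y=3\Sigma_6+\Sigma_4$. Since
$$V(ta+\tilde h)=16t^3+Yt^2+\tfrac12J(\tilde h)t+V(\tilde h),$$
we obtain
$$c_2(Q)=\tfrac32-\tfrac12\,\omega(\tilde h),\qquad\omega(\tilde h)=\frac{Y^2}{24}-J(\tilde h).$$
By Lemma 13(a) and homogeneity, the quadratic form $\omega$ is positive semidefinite. Its kernel consists of the vectors $(\lambda a_F+\ell_F(z))$.

The numbers $\Sigma_6,\Sigma_4$ are integers. Also $J(\tilde h)$ is an odd integer, since $J(\frac12\mathbf 1)=9$ and each row sum of the Hessian has the parity of its diagonal entry.

If $Y$ is even, then $Y^2\equiv0,4,16$ or $36\pmod{48}$. This gives $\omega(\tilde h)\ge\frac12$.

If $Y$ is odd, then $\Sigma_6-\Sigma_4$ is odd. Let $\bar h$ be the average of $\tilde h$ under the symmetries of $P$. Direct substitution gives
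$$\omega(\tilde h)=\omega(\bar h)+\omega(\tilde h-\bar h)=\tfrac38(\Sigma_6-\Sigma_4)^2+\omega(\tilde h-\bar h)\ge\tfrac38.$$
Equality means that one of the integer vectors $\tilde h\mp\frac12\mathbf 1$ is the height vector of a homothet of $P$. By unimodularity, this homothet has lattice vertices, so it is a lattice translate of an integer dilate.

Thus $c_2$ is maximized by exactly two classes: the lattice points of $tP$, and those of its interior. By Ehrhart reciprocity, their centred polynomials are $16x^3+\frac{21}{16}x\pm\frac{13}{128}$, with the plus sign for $tP$. So $tP$ gives the only extremal class, and Theorem 1 applies with $x=t+\frac5{16}$. ∎

**Proof of Corollary 6.** Let $A_n$ be nested optimal sets. Put $x_k=(y_0+k\rho)/(dv)$, and let $n_k$ be the size of a crystal of radius $x_k$ and bounded skew. Then $D(A_{n_k})=O(k^{d-3})$. By (6) and (7), the crystal $Q^k=\bigcap_FH_F^k$ of $A_{n_k}$ has bounded skew and differs from $A_{n_k}$ in $O(k^{d-2})$ points. It therefore has radius $x_k$, and $|Q^k\setminus Q^{k+1}|=O(k^{d-2})$.

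This forces $H_F^k\subset H_F^{k+1}$ for large $k$. Otherwise some layer of $H_F^k$ within $C_0$ of its top is missing from $H_F^{k+1}$, and that layer contains at least $ck^{d-1}$ points of $Q^k$.

By Lemma 13(b), the values $v_F$ of the added layers sum to $\rho$. So if $v_F>\rho$, then $H_F^k$ is eventually constant. By central symmetry the same holds for the opposite facet. The crystals $Q^k$ would then have bounded width, which is impossible. Hence every $v_F$ equals $\rho$.

In the stated vertex problem, $v_F$ takes the values $2^{d-1}$ and $2^d$. In the FCC lattice it takes two values in the ratio $3:1$. ∎
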